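\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand\R{{\mathbb{R}}}
\newcommand\eps{\varepsilon}
\newcommand\cE{\mathcal{E}}
\newcommand\cL{\mathcal{L}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Blowup rate of scale-invariant norms]
{Optimal blowup rate of scale-invariant Besov norms for the nonlinear heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35K58 (primary), 35B44, 30H25 (secondary)}
\keywords{Blowup, Nonlinear Heat Equation, Critical norm, Besov}

\begin{abstract}
Let $u$ be a solution of $u_t-\Delta u=|u|^{b-1}u$ in $\R^n$ that blows up at a time $T$. We prove that, unless $b$ is one of the exponents $(k+2)/(k-2)$ with $3\le k\le n$, the function $u(t)$ has critical size at every length scale between $\sqrt{T-t}$ and $1$. Its norm in $\dot B^{-2/(b-1)}_{\infty,q}$, $q<\infty$, is therefore at least $c|\log(T-t)|^{1/q}$, and $\int|u(t)|^{n(b-1)/2}\ge c|\log(T-t)|$. Nothing is assumed about the sign, the symmetry or the type of the blowup. This gives the optimal rate in the critical norm problem of Brezis and Cazenave. We also prove that, for every $b\ne(n+2)/(n-2)$, all scale-invariant Besov norms with finite indices tend to infinity.
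\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the size, near the blowup time, of the real solutions of
\begin{equation}\label{NLH}
\begin{cases}
\partial_t u=\Delta u+|u|^{b-1}u, & x\in\R^n,\quad 0<t<T,\\
u(x,0)=u_0(x),
\end{cases}
\end{equation}
where $n\ge1$, $b>1$ and $u_0\in L^\infty(\R^n)$. There is a unique maximal solution that is bounded on $\R^n\times[0,t]$ for all $t<T$, and it is classical for $t>0$. If $T<\infty$, then $\|u(t)\|_\infty\to\infty$. We call $a\in\R^n$ a \emph{blowup point} if $u$ is unbounded in every neighbourhood of $(a,T)$. A general reference is \cite{QS}. Throughout,
\[
\beta=\frac1{b-1},\qquad \kappa=\beta^\beta,\qquad p_c=\frac{n(b-1)}2,\qquad b_k=\frac{k+2}{k-2}\quad(k\ge3),
\]
and $b_1=b_2=\infty$. The blowup is of type I if $(T-t)^\beta\|u(t)\|_\infty$ stays bounded, and of type II otherwise. What can happen depends on the position of $b$ relative to the Sobolev exponent $b_n$.
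\begin{enumerate}
\item[-] If $b<b_n$, every blowup is of type I \cite{GK87,GMS}.
\item[-] If $b=b_n$, a solution can blow up by concentrating a stationary state, while remaining bounded in the energy space \cite{Sch}.
\item[-] If $b>b_n$, there are, in suitable ranges of $b$, nonconstant self-similar singularities \cite{BQ,Lep,Troy} and several kinds of type II singularities \cite{Col,dPMW}. Radial solutions are well understood \cite{MM}, but there is no classification in general.
\end{enumerate}
Our results are mainly of interest in the third case. Their proofs need no description of the singularity.

\section{Motivations and overview of the main results}

The equation is invariant under $u\mapsto\lambda^{2\beta}u(\lambda x,\lambda^2t)$. This scaling preserves the norm of $L^{p_c}$ and those of the Besov spaces
\[
\dot B^{s_p}_{p,q},\qquad s_p=\frac np-2\beta,\qquad 1\le p,q\le\infty .
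\]
These spaces increase with $p$ and $q$, up to $\dot B^{-2\beta}_{\infty,\infty}$. One would like to know which of these norms detect blowup.

At the initial time, and for $p_c>1$, the answer is known. Smallness of $u_0$ in $\dot B^{s_p}_{p,q}$ gives a global solution if $p_c<p<bp_c$ \cite{Mey,MYZ}. Answering a question of Meyer, Brandolese and Cortez \cite{BC} showed, for the nonlinearity $u^b$ with integer $b$, that data arbitrarily small in $\dot B^{-2/b}_{bp_c,q}$ can blow up when $q>b$. Diebou and Phuc \cite{DP} proved that this cannot happen when $q=b$.

At the blowup time, the question goes back to Brezis and Cazenave \cite{BreCaz}, who asked whether the $L^{p_c}$ norm has to become infinite. Their problem was solved by Mizoguchi and Souplet for type I blowup, and by Miura and Takahashi for $b>b_n$.

\begin{theorem}[See \cite{MS,MT1,MT2}]\label{known}
Let $p_c>1$, $b\ne b_n$ and $u_0\in L^{p_c}\cap L^\infty$. If $T<\infty$, then $\|u(t)\|_{p_c}\to\infty$ as $t\to T$.
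\end{theorem}

Two questions remain. The first is the rate of divergence. For $b>b_n$, the best general result we know is due to Barker, Miura and Takahashi \cite{BMT}. It bounds $\|u(t)\|_{p_c}$ from below, along a sequence of times, by a power of $\log\log\log\log\frac1{T-t}$. They obtain a single logarithm under the additional assumption that $u(t)$ stays bounded in $L^{p_c,\infty}$. The second question is how weak the norm may be. In view of \cite{BC}, one could suspect that Besov norms with $p\ge bp_c$ are unable to see a singularity.

Our main theorem answers both questions for all but finitely many exponents.

\begin{theorem}\label{main}
Let $n\ge1$ and $b>1$, with $b\ne b_k$ for $3\le k\le n$. Let $u_0\in L^\infty(\R^n)$ and assume $T<\infty$.
\begin{itemize}
\item[(i)] There is $\eps\in(0,1)$ such that, whenever $\eps^{-1}\sqrt{T-t}\le r\le\eps$,
\[
|u(\cdot,t)|>\eps\,r^{-2\beta}\quad\text{on some ball of radius }\eps r .
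\]
If $a$ is a blowup point, this ball can be chosen inside $B_r(a)$.
\item[(ii)] For $1\le q<\infty$ there is $c>0$ such that, for all $t$ close to $T$,
\[
\|u(t)\|_{B^{-2\beta}_{\infty,q}}\ge c\,|\log(T-t)|^{1/q}.
\]
Consequently the same bound holds in $\dot B^{s_p}_{p,q}$ for every $1\le p\le\infty$.
\item[(iii)] There is $c>0$ such that, for all $t$ close to $T$,
\[
\int|u(x,t)|^{p_c}\,dx\ge c\,|\log(T-t)| .
\]
If $a$ is a blowup point, the integral can be restricted to $B_1(a)$.
\end{itemize}
\end{theorem}

In dimension three, only the exponent $b=5$ is excluded. Letting $t\to T$ in (i) also gives a lower bound on the final profile: at every isolated blowup point,
\[
\limsup_{x\to a}\,|x-a|^{2\beta}|u(x,T)|>0 .
\]

The rates cannot be improved. For instance, if $3\le n\le10$ and $b>b_n$, there are self-similar solutions with $0<u\le C(|x|+\sqrt{T-t})^{-2\beta}$ that blow up at the origin \cite{BQ,Lep,Troy}. They satisfy
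\[
2^{-2\beta j}\|\Delta_ju(t)\|_\infty\le C\min\bigl\{1,(2^j\sqrt{T-t})^{-2\beta}\bigr\}.
\]
So the reverse inequalities hold in (ii), and in (iii) on $B_1(0)$, and the norm with $q=\infty$ stays bounded. Finite energy solutions whose critical Sobolev norm grows like $|\log(T-t)|^{1/2}$ are constructed in \cite{CRS}.

Nor can the restriction on $b$ simply be removed. Schweyer's solution \cite{Sch}, with $n=4$ and $b=b_4=3$, blows up and stays bounded in $\dot H^1\subset L^4\cap\dot B^{-1}_{\infty,2}$. Adding dummy variables, we see that (ii) is false for $b=3$ in every dimension $n\ge4$. For the excluded exponents other than $b_n$, we can still extend Theorem~\ref{known} to Besov spaces, without a rate.

\begin{theorem}\label{second}
Let $b>1$, $b\ne b_n$ and $1\le p,q<\infty$. If $u_0\in L^\infty(\R^n)$ and $T<\infty$, then $\|u(t)\|_{\dot B^{s_p}_{p,q}}\to\infty$ as $t\to T$.
\end{theorem}

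In particular, for odd $b\ne b_n$ and $b<q<\infty$, the solutions of \cite{BC} tend to infinity in the very norm in which they start arbitrarily small.

Here is the idea of the proof of Theorem~\ref{main}. If (i) fails, rescaling produces a limit that is singular at the final time, although its final value is zero. Combining rescaling with backward uniqueness is the method of Escauriaza, Seregin and \v Sver\'ak \cite{ESS}, and it was applied to \eqref{NLH} in \cite{MS,MT1}. In those works a bound on a critical norm, or a type I bound, controls the limit at spatial infinity. We have no such bound, since we want to prove that a norm grows. We use only the weighted energy of Giga and Kohn \cite{GK85,GK87}, and obtain control at infinity from Federer's dimension reduction, in the parabolic form of \cite{Whi}.

Two configurations survive this reduction. In the first, the limit is zero but energy is lost in the limit. This forces $b=b_k$; the role of these exponents in the loss of compactness was identified by Wang and Wei \cite{WW}. In the second, the limit is the spatially constant solution. We exclude it by localizing the maximum principle of Friedman and McLeod \cite{FM}. For related results on solutions close to the constant one, see \cite{MZ,WWW}. The $\eps$-regularity lemma that we use is a version of that of \cite{CDZ}.

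For the Navier--Stokes equations, the analogue of Theorem~\ref{second} is proved in \cite{GKP,Alb}. Tao \cite{Tao} obtained a triple logarithmic rate in $L^3$, and Barker and Prange \cite{BP} a single logarithm under a type I bound. As in those two papers, our logarithm counts the scales at which the solution is large.

\section{Preliminaries}

\subsection*{Besov norms}
Let $\Delta_j$ be the homogeneous Littlewood--Paley blocks. We set $\|g\|_{\dot B^s_{p,q}}=\|(2^{js}\|\Delta_jg\|_p)_{j\in\mathbb Z}\|_{\ell^q}$ if $g=\sum_j\Delta_jg$ in $\mathcal S'$, and $\|g\|_{\dot B^s_{p,q}}=\infty$ otherwise. In the inhomogeneous norm, the frequencies $j<0$ form a single block. By Bernstein's inequalities,
\[
\dot B^{s_p}_{p,q}\subset\dot B^{s_{p'}}_{p',q'}\subset B^{-2\beta}_{\infty,q'}\qquad(p\le p',\ q\le q').
\]
Fix $\varphi\in C_c^\infty(B_1)$ with $\varphi\ge0$ and $\int\varphi=1$. Put $\varphi_\ell=\ell^{-n}\varphi(\cdot/\ell)$ and
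\[
\Phi_g(x,\ell)=\ell^{2\beta}(\varphi_\ell*g)(x).
\]
For every $N$ we have $\|\varphi_\ell*\Delta_jg\|_p\le C_N\min\{1,(2^j\ell)^{-N}\}\|\Delta_jg\|_p$, and the same is true for any Schwartz function in place of $\varphi$. Summing over $j$ gives
\begin{equation}\label{bes1}
\int_0^1\|\Phi_g(\cdot,\ell)\|_\infty^q\,\frac{d\ell}\ell\le C\|g\|_{B^{-2\beta}_{\infty,q}}^q
\end{equation}
and, if $\max\{1,p_c\}<p<\infty$,
\begin{equation}\label{bes2}
\Bigl(\int_0^\infty\!\!\int|\Phi_g|^p\,\frac{dx\,d\ell}{\ell^{n+1}}\Bigr)^{1/p}+\sup_{x,\ell}\bigl(|\Phi_g|+\ell|\nabla_{x,\ell}\Phi_g|\bigr)\le C\|g\|_{\dot B^{s_p}_{p,p}}.
\end{equation}

\subsection*{The weighted energy}
Set
\[
m=\frac{2(b+1)}{b-1}=2+4\beta .
\]
Thus $m>2$, and $b=b_k$ if and only if $m=k$. For $z=(x_0,t_0)$ we write
\[
Q_r(z)=B_r(x_0)\times(t_0-r^2,t_0),\qquad u_{z,r}(x,t)=r^{2\beta}u(x_0+rx,t_0+r^2t).
\]
Let $G_\tau$ be the heat kernel and $\rho=G_1$. If $u$ is a solution defined for $t<t_0$, let
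\[
w(y,s)=\tau^\beta u(x_0+\sqrt\tau\,y,t_0-\tau),\qquad\tau=e^{-s}.
\]
Then $\rho w_s=\dv(\rho\nabla w)-\beta\rho w+\rho|w|^{b-1}w$. Define
\[
e=\frac{|\nabla w|^2}2+\frac{\beta w^2}2-\frac{|w|^{b+1}}{b+1},\qquad E_z(\tau)=\int e(y,s)\rho(y)\,dy .
\]
Multiplying the equation by $w_s$ and by $w$ gives the identities of \cite{GK85,GK87}:
\begin{align}
\partial_s(e\rho)&=\dv(\rho w_s\nabla w)-\rho w_s^2,\label{id1}\\
e\rho&=\tfrac1m\rho|w|^{b+1}+\tfrac14\bigl(\dv(\rho\nabla w^2)-\rho\,\partial_sw^2\bigr).\label{id2}
\end{align}
By \eqref{id1}, $E_z$ is nondecreasing in $\tau$. By \eqref{id2} and Jensen's inequality, $I=\int w^2\rho$ satisfies $I'\ge\frac4m(I^{(b+1)/2}-mE_z)$. If the right-hand side were positive at some $s$, then $I$ would become infinite at a finite later $s$. Hence
\begin{equation}\label{L2}
\Bigl(\int w^2\rho\,dy\Bigr)^{(b+1)/2}\le mE_z(\tau).
\end{equation}

Let $\cE(\Lambda,L)$ be the class of solutions on $\R^n\times(-2L,0)$ that are bounded for $t\le-\delta$, for each $\delta>0$, and satisfy
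\[
E_z(\tau)\le\Lambda\qquad\text{for all }z\in\R^n\times(-L,0],\quad0<\tau<L .
\]
If $u$ solves \eqref{NLH} and $T<\infty$, then $u$ and $\nabla u$ are bounded for $T/4\le t\le T/2$. By monotonicity there is $\Lambda$ such that
\begin{equation}\label{class}
u_{(a,T),r}\in\cE\bigl(\Lambda,T/(4r^2)\bigr)\qquad\text{for all }a\in\R^n,\ r>0 .
\end{equation}
From now on $\Lambda$ is fixed, and constants may depend on $n,b,\Lambda$.

Let $u\in\cE(\Lambda,L)$. Integrate \eqref{id1} and \eqref{id2} over an $s$-interval of length $\log4$, and use \eqref{L2}. This bounds $\iint(w_s^2+|w|^{b+1})\rho$, hence also $\iint|\nabla w|^2\rho$. In the original variables,
\begin{equation}\label{morrey}
\int_{t_0-4r^2}^{t_0-r^2}\int_{B_r(x_0)}\bigl(|u|^{b+1}+|\nabla u|^2+r^2u_t^2\bigr)\,dx\,dt\le Cr^{n+2-m}
\end{equation}
for all $x_0\in\R^n$, $-L<t_0\le0$ and $4r^2<L$.

\begin{lemma}\label{epsreg}
There is $\eps_0=\eps_0(n,b)>0$ such that, if $E_z(r^2)\le\eps_0$ for all $z\in Q_r(z_0)$, then $|u|\le(4/r)^{2\beta}$ in $Q_{r/2}(z_0)$.
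\end{lemma}

\begin{proof}
We may take $r=1$ and $z_0=(0,0)$. Fix $t_1\in(-\frac14,0)$ and let $K_\lambda=\overline{B_\lambda}\times[-\lambda^2,t_1]$. Choose $\lambda\in[\frac12,1)$ maximizing $(1-\lambda)^{2\beta}\max_{K_\lambda}|u|$, and $z_1\in K_\lambda$ at which $M=\max_{K_\lambda}|u|$ is attained. With $d=(1-\lambda)/2$, we have $|u|\le2^{2\beta}M$ in $Q_d(z_1)$.

Suppose that $r_1=M^{-1/(2\beta)}<d$. Then $|u_{z_1,r_1}|\le2^{2\beta}$ in $Q_1(0)$ and $|u_{z_1,r_1}(0,0)|=1$. By interior H\"older estimates, $|u_{z_1,r_1}|\ge\frac12$ in $Q_c(0)$, with $c=c(n,b)$. This contradicts \eqref{L2}, at the centre $z_1$ and with $\tau=c^2r_1^2/2$, if $\eps_0$ is small. So $Md^{2\beta}\le1$, whence $\max_{K_{1/2}}|u|\le4^{2\beta}$. Let $t_1\to0$.
\end{proof}

\subsection*{Limits of solutions}
Let $u_k\in\cE(\Lambda,L_k)$ with $L_k\to\infty$. By \eqref{morrey}, along a subsequence,
\[
u_k\to U\ \text{ in }C_{loc}\bigl((-\infty,0);L^2_{loc}\bigr),\qquad |u_k|^{b+1}dx\,dt\rightharpoonup\mu\ \text{ on }\R^n\times(-\infty,0).
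\]
We call $F=(U,\mu)$ a \emph{flow}, and say that $(u_k)$ \emph{generates} it. We have $|U|^{b+1}dx\,dt\le\mu$, and $F$ inherits the bounds \eqref{morrey}, with $\mu$ in place of $|u|^{b+1}dx\,dt$. The convergence is metrizable. By a diagonal argument, every sequence of flows has a subsequence converging to a flow.

For $z\in\R^n\times(-\infty,0]$, let $F_{z,r}$ be the flow generated by $(u_k)_{z,r}$. We say that $F$ is \emph{self-similar} if $F_{0,r}=F$ for all $r>0$, and \emph{static} if it is invariant under backward translations in time.

Fix $\chi\in C_c^\infty((0,\log4))$ with $\chi\ge0$ and $\int\chi=1$. For a solution $u$, set
\[
\Theta(z,r)=\int\chi\bigl(\log(\tau/r^2)\bigr)E_z(\tau)\,\frac{d\tau}\tau .
\]
This is nondecreasing in $r$, and $E_z(r^2)\le\Theta(z,r)\le E_z(4r^2)$. By \eqref{id2},
\begin{equation}\label{Theta}
\Theta(z,r)=\iint\Bigl(\frac{\tau^{2\beta}}m\,\chi\,|u|^{b+1}-\frac{\tau^{2\beta-1}}4\,\chi'\,u^2\Bigr)G_\tau(x-x_0)\,dx\,dt,
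\end{equation}
where $\tau=t_0-t$, and $\chi,\chi'$ are evaluated at $\log(\tau/r^2)$. We use \eqref{Theta}, with $\mu$ and $U^2$, to define $\Theta$ for flows. The Gaussian tails are uniformly small, because \eqref{morrey} is uniform in $x_0$. Hence $\Theta$ is continuous, and it converges locally uniformly in $(z,r)$ whenever solutions or flows converge.

Let $\theta(z)=\lim_{r\to0}\Theta(z,r)$. A point $z\in\R^n\times(-\infty,0]$ is \emph{singular} if $\theta(z)\ge\eps_0$, and \emph{regular} otherwise. The singular set is closed, as $\theta$ is upper semicontinuous, and it has all the symmetries of $F$.

\begin{lemma}\label{regsing}
Let $(u_k)$ generate $F$.
\begin{itemize}
\item[(a)] If $z$ is regular, then for large $k$ the $u_k$ are uniformly bounded near $z$. Near $z$ they converge to $U$ in $C^{2,1}$, up to $t=0$ if $t_0=0$, and $\mu=|U|^{b+1}dx\,dt$.
\item[(b)] There are constants $R,c>0$ such that, if $z$ is singular,
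\[
\mu\bigl(B_{Rr}(x_0)\times[t_0-4r^2,t_0-r^2]\bigr)\ge c\,r^{n+2-m}\qquad\text{for all }r>0 .
\]
In particular, $z$ is regular if $\mu$ has a bounded density in some $Q_r(z)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Choose $r$ with $\Theta(z,r)<\eps_0$. For large $k$, the energies $E_{z'}(r^2)$ of $u_k$ are below $\eps_0$ for all $z'$ in a fixed neighbourhood of $z$ in $\{t\le0\}$. Apply Lemma~\ref{epsreg} with a smaller radius, and then interior parabolic estimates.

(b) By scaling, take $r=1$. We have $\Theta(z,1)\ge\eps_0$. If $R$ is large, the region $|x-x_0|\ge R$ contributes at most $\eps_0/2$ to \eqref{Theta}. By H\"older's inequality the rest is at most $C_R(A+A^{2/(b+1)})$, where $A$ is the measure to be estimated.
\end{proof}

A \emph{tangent flow} of $F$ at $z$ is a limit of $F_{z,r_j}$ with $r_j\to0$.

\begin{lemma}\label{tangent}
A flow for which $\Theta(0,\cdot)$ is constant is self-similar. Every tangent flow $F'$ of $F$ at $z$ is self-similar, has density $\theta(z)$ at the origin, and inherits the translation invariances of $F$. If $F$ is self-similar, then moreover:
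\begin{itemize}
\item[(a)] if $z=(x_0,0)$, then $F'$ is invariant under translations along $\R x_0$;
\item[(b)] if $t_0<0$, then $F'$ is static.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $\Theta(0,\cdot)$ is constant, and let $w_k$ correspond to $u_k$ and the centre $0$. By \eqref{id1}, $\iint|\partial_sw_k|^2\rho\to0$ on bounded $s$-intervals. So the limit of $w_k$ does not depend on $s$. By \eqref{id1} again, $\partial_s(e_k\rho)\to0$ in distributions. By \eqref{id2}, the limit of $|w_k|^{b+1}dy\,ds$ does not depend on $s$ either. Thus the flow is self-similar. For a tangent flow, $\Theta(0,r)=\lim_j\Theta_F(z,rr_j)=\theta(z)$. Translation invariances clearly pass to the limit.

If $F$ is self-similar, then $F_{z,r}$ is invariant under the scalings
\[
(x,t)\mapsto\Bigl(\lambda x+\frac{\lambda-1}r\,x_0,\ \lambda^2t+\frac{\lambda^2-1}{r^2}\,t_0\Bigr),
\]
with the amplitude rescaled accordingly. For (a), take $\lambda=1+hr_j$ with $h\in\R$. For (b), take $\lambda=1+hr_j^2$ with $h>0$. Then let $j\to\infty$.
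\end{proof}

Finally, we shall use two classical uniqueness theorems.
\begin{enumerate}
\item[-] \emph{Backward uniqueness} \cite[Section 5]{ESS}. Let $P$ be a half-space. If $v$ is bounded and $C^{2,1}$ on $\overline P\times[-\delta,0]$, $|v_t-\Delta v|\le C|v|$ and $v(\cdot,0)=0$, then $v\equiv0$.
\item[-] \emph{Unique continuation} \cite{Aro}. Let $W$ be $C^2$ on a connected open set, with $|\Delta W|\le C(|W|+|\nabla W|)$ locally. If $W$ vanishes on a ball, then $W\equiv0$.
\end{enumerate}

\section{Proof of the main theorems}

For a self-similar flow, we write
\[
W=U(\cdot,-1),\qquad S=\{y:(y,-1)\text{ is singular}\}.
\]
The singular points with $t<0$ are then the points $(\sqrt{-t}\,y,t)$ with $y\in S$.

\begin{lemma}\label{BU}
Let $F$ be self-similar. Then $\mathcal H^{n-1}(S)=0$. Suppose in addition that $F$ is invariant under translations along a subspace $H\ne\R^n$, and that for every $x\notin H$ the point $(x,0)$ is regular and $U(x,0)=0$. Then $U=0$ almost everywhere.
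\end{lemma}

\begin{proof}
Let $r$ be small, and let $y_1,\dots,y_J$ be $2Rr$-separated points of a fixed bounded part of $S$. Put $t_i=-1-5ir^2$ for $0\le i\le r^{-2}$. The sets $B_{Rr}(\sqrt{-t_i}\,y_j)\times[t_i-4r^2,t_i-r^2]$ are disjoint and lie in a fixed compact set. By Lemma~\ref{regsing}(b), $J\le Cr^{m-n}$. Since $m>2$, this gives $\mathcal H^{n-1}(S)=0$. As $S$ is closed, $\R^n\setminus S$ is connected.

Now make the additional assumptions, and let $x'$ be the projection of $x$ on $H^\perp$. The unit sphere of $H^\perp$ is compact. So there is $\delta>0$ such that the set $\{|x'|=1\}\times[-\delta,0]$ is regular and $U$ is bounded on it. By self-similarity, the same holds on $\{|x'|\ge1\}\times[-\delta,0]$. The set $\{|x'|\ge1\}$ contains a half-space, and by backward uniqueness $U$ vanishes there for $-\delta\le t\le0$. Hence $W$ vanishes on a ball. Outside $S$, it solves
\[
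\Delta W-\tfrac12y\cdot\nabla W-\beta W+|W|^{b-1}W=0 .
\]
By unique continuation, $W=0$ in $\R^n\setminus S$.
\end{proof}

The next lemma is the only place where the exponents $b_k$ have to be excluded.

\begin{lemma}\label{ghost}
Assume $m\notin\{3,\dots,n\}$. If a flow has $U=0$, then $\mu=0$.
\end{lemma}

\begin{proof}
Call a flow with $U=0$ and $\mu\ne0$ a \emph{defect}. By Lemma~\ref{regsing}(a), every point in the support of a defect is singular. Tangent flows of a defect at singular points are again defects, since they have positive density at the origin.

Suppose that a defect exists. Taking tangent flows twice, at points with negative time, we get from Lemma~\ref{tangent} a defect that is self-similar and static. Among such defects, choose one that is invariant along a subspace $H$ of the largest possible dimension. We have
\[
\mu=\nu\otimes dt,\qquad\nu(\lambda A)=\lambda^{n-m}\nu(A)\quad(\lambda>0).
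\]
If $x_0\in\supp\nu$, then $\theta(x_0,0)=\theta(x_0,-1)\ge\eps_0$. A tangent flow at $(x_0,0)$ is a static self-similar defect, invariant along $H+\R x_0$. So $x_0\in H$. Thus $\nu$ is a positive multiple of the Lebesgue measure on $H$, and $n-m=\dim H$. As $m>2$, this means $m\in\{3,\dots,n\}$.
\end{proof}

We turn to the spatially constant solution. The point of the following lemma is that positivity lasts up to the final time, whatever singularities may form further away.

\begin{lemma}\label{ODE}
Let $(u_k)$ generate the flow $U=\kappa(-t)^{-\beta}$, $\mu=U^{b+1}dx\,dt$. Then there is $\tau_0>0$ such that $u_k\ge1$ in $B_1\times[-\tau_0,0)$ for all large $k$.
\end{lemma}

\begin{proof}
By Lemma~\ref{regsing}, $u_k\to U$ locally in $C^{2,1}$ for $t<0$. We write $u=u_k$ and
\[
\tau=-t,\qquad d=(|x|-1)_+,\qquad\xi=d\,\tau^{-1/4}.
\]
For $0<\tau_0\le\frac12$, consider the shrinking domains
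\[
D=\{0<\tau\le2\tau_0,\ \xi\le1\},\qquad D'=\{0<\tau\le\tau_0,\ \xi\le1-\tau^{1/4}\}.
\]
Let $t_*=t_*(k)$ be the first time at which $\tau^\beta|u|=2\kappa$ at some point $(x_*,t_*)\in D$. Put $t_*=0$ if there is no such time. Then $t_*\to0$ as $k\to\infty$. If $(x,t)\in D'$, then $Q_{\sqrt\tau}(x,t)\subset D$. So interior estimates give $K=K(n,b)$ such that
\begin{equation}\label{K}
|u_t|+|u|^b\le\tfrac12K\tau^{-b\beta}\qquad\text{in }D'\cap\{t\le t_*\}.
\end{equation}
Fix $\delta\in(0,1)$ with $\delta(2\kappa)^b<\kappa/2$. Then fix $\eta\in(0,\frac14)$ small and $N$ large, so that
\begin{gather*}
\gamma:=2\eta(2\kappa)^b+K(1+\delta)^{-N/4}\le\kappa/4,\qquad 4K/N\le\kappa,\\
N\ge2^{b+2}b\beta,\qquad N>4+4b\beta .
\end{gather*}
The number $\tau_0$ is chosen last, and small.

\smallskip
\noindent\textbf{Step 1: a differential inequality.} Let $\cL=\partial_t-\Delta-b|u|^{b-1}$. Then $\cL u_t=0$. By convexity, $\cL|u|^b\le0$, in the weak sense if $b<2$. Set
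\[
\Psi=K\tau^{-b\beta}\xi^N=K\tau^{-b\beta-N/4}d^N .
\]
In $D'\cap\{t\le t_*\}$ we have $b|u|^{b-1}\le2^{b-1}b\beta/\tau\le N/(8\tau)$ and $d\le1$. Therefore
\[
\cL\Psi\ge K\tau^{-b\beta-N/4}d^{N-2}\Bigl(\frac{Nd^2}{8\tau}-N(N+n)\Bigr).
\]
The right-hand side is negative only where $d^2\le8(N+n)\tau$, and there it is at least $-C_N\tau^{N/4-1-b\beta}$. Hence $\cL\Psi\ge-1$ if $\tau_0$ is small.

Let $\sigma(t)=e^{t+\tau_0}-1$, and define $\alpha(t)$ by $\alpha(-\tau_0)=1-\eta$ and $\alpha'=-(b-1)\sigma$. For small $\tau_0$ we have $0\le\sigma\le1$ and $1-2\eta\le\alpha\le1$ on $[-\tau_0,0]$. The function
\[
J=u_t-\alpha|u|^b+\sigma+\Psi
\]
satisfies, by Young's inequality,
\[
\cL J\ge\sigma\bigl((b-1)|u|^b+1-b|u|^{b-1}\bigr)\ge0 .
\]
At $t=-\tau_0$ we have $J\ge0$ for large $k$, because $U_t=U^b>0$. On the lateral boundary of $D'$ we have $\xi^N\ge\frac12$ if $\tau_0$ is small, so $J\ge0$ there by \eqref{K}. The maximum principle gives
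\begin{equation}\label{FMc}
u_t\ge(1-2\eta)|u|^b-1-\Psi\qquad\text{in }D'\cap\{t\le t_*\}.
\end{equation}

\smallskip
\noindent\textbf{Step 2: $t_*=0$ for large $k$.} Otherwise, along a subsequence, the solutions $v_k=(u_k)_{(x_*,0),\sqrt{-t_*}}$ generate a flow, whose first component we call $V$. Fix a compact subset of $\{t<-1\}$. At the original points corresponding to its points $(x,t)$, we have $\xi\le|t|^{-1/4}+o(1)$ uniformly. So these original points lie in $D'\cap\{t\le t_*\}$ for large $k$. It follows that, on $\R^n\times(-\infty,-1)$, the convergence holds locally in $C^{2,1}$ and
\begin{equation}\label{Vb}
|V|\le2\kappa|t|^{-\beta},\qquad V_t\ge(1-2\eta)|V|^b-K|t|^{-b\beta-N/4}.
\end{equation}
By Lemma~\ref{regsing}(b), the points with $t=-1$ are regular too. Hence $|V(0,-1)|=2\kappa$.

For the original sequence, $\Theta((x,0),1)\to\kappa^{b+1}/m$ uniformly for $|x|\le3$. By monotonicity and \eqref{L2}, we get $\int w^2\rho\le\kappa^2+o(1)$ at all these centres and for all $\tau\le1$. After rescaling and passing to the limit, this implies
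\[
e^{|t|\Delta}|V(t)|\le\kappa|t|^{-\beta}\qquad(t<-1).
\]
Let $t_1=-1-\delta$. By \eqref{Vb} and the equation, $\Delta V(t_1)\ge V_t(t_1)-|V(t_1)|^b\ge-\gamma$. Therefore
\[
V(t_1)\le e^{|t_1|\Delta}V(t_1)+\gamma|t_1|\le\kappa+2\gamma\le\tfrac32\kappa .
\]
Integrating the second inequality of \eqref{Vb} from $t=-\infty$ gives $V(t_1)\ge-4K/N\ge-\kappa$. By Duhamel's formula,
\[
|V(0,-1)|\le\tfrac32\kappa+\delta(2\kappa)^b<2\kappa,
\]
a contradiction.

\smallskip
So \eqref{FMc} holds in all of $D'$ for large $k$. On $B_1$ we have $\Psi=0$, hence $u_t\ge-1$. Thus $u\ge\kappa\tau_0^{-\beta}-\tau_0-o(1)\ge1$ in $B_1\times[-\tau_0,0)$, if $\tau_0$ is small.
\end{proof}

Let $\Omega\subset\R^n$ be open. We say that a flow \emph{vanishes finally in $\Omega$} if it is generated by a sequence $(u_k)$ for which there are negative times $t_k\to0$ with
\begin{equation}\label{vanish}
\inf_B|u_k(\cdot,t_k)|\to0\qquad\text{for every ball }B\subset\Omega .
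\end{equation}
It is enough to require this for balls with rational centre and radius. By a diagonal argument, every tangent flow at a point of $\Omega\times\{0\}$ then vanishes finally in $\R^n$. Also, by Lemma~\ref{regsing}(a), $U(x,0)=0$ whenever $x\in\Omega$ and $(x,0)$ is regular.

\begin{proposition}\label{key}
Assume $m\notin\{3,\dots,n\}$. A flow that vanishes finally in $\Omega$ has no singular point in $\Omega\times\{0\}$.
\end{proposition}

\begin{proof}
Suppose that it has one, and take a tangent flow there. This flow is self-similar, is singular at the origin, and vanishes finally in $\R^n$. Among the flows with these three properties, choose one, $F$, that is invariant along a subspace $H$ of the largest possible dimension. By Lemma~\ref{tangent}(a), every point $(x,0)$ with $x\notin H$ is regular. At these points $U(x,0)=0$.

\smallskip
\noindent\textbf{The case $H\ne\R^n$.} Lemma~\ref{BU} gives $U=0$, and Lemma~\ref{ghost} gives $\mu=0$. Then $\Theta\equiv0$, although the origin is singular.

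\smallskip
\noindent\textbf{The case $H=\R^n$.} The set $S$ is translation invariant and $\mathcal H^{n-1}(S)=0$, so $S$ is empty. Hence $\mu=|U|^{b+1}dx\,dt$, and $W$ is a constant with $|W|^{b-1}W=\beta W$. Since the origin is singular, $W=\pm\kappa$. Lemma~\ref{ODE}, applied to $\pm u_k$, contradicts \eqref{vanish}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We claim that there is $\eps\in(0,1)$ such that, for all $a\in\R^n$ and $\eps^{-1}\sqrt{T-t}\le r\le\eps$, one of the following holds:
\begin{itemize}
\item[(A)] $|u(\cdot,t)|>\eps r^{-2\beta}$ on a ball of radius $\eps r$ contained in $B_r(a)$;
\item[(B)] $|u|\le\eps^{-1}r^{-2\beta}$ in $Q_{\eps r}(a,T)$.
\end{itemize}
Suppose that both fail for $\eps=1/k$ and some $a_k,r_k,t_k$. By \eqref{class}, a subsequence of $u_k=u_{(a_k,T),r_k}$ generates a flow. Since (A) fails, this flow vanishes finally in $B_1$, with the times $(t_k-T)/r_k^2$. Since (B) fails, the origin is singular, by Lemma~\ref{regsing}(a). This contradicts Proposition~\ref{key} and proves the claim.

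Now (B) is false if $a$ is a blowup point. Also, for a given $r$, it cannot hold for all $a\in\R^n$, because $\|u(t)\|_\infty\to\infty$. This proves (i).

On the ball given by (i), the continuous function $u(\cdot,t)$ has constant sign. Averaging over this ball, with $\ell=\eps r$, we obtain
\[
\|\Phi_{u(t)}(\cdot,\ell)\|_\infty\ge\eps^{1+2\beta}\qquad\text{for }\sqrt{T-t}\le\ell\le\eps^2 .
\]
Together with \eqref{bes1}, this gives (ii).

Finally, put $\lambda=\eps r^{-2\beta}$ in (i). Since $n/(2\beta)=p_c$, we find
\[
\bigl|\{|u(\cdot,t)|>\lambda\}\bigr|\ge c\lambda^{-p_c}\qquad\text{for }\eps^{1-2\beta}\le\lambda\le\eps^{1+2\beta}(T-t)^{-\beta}.
\]
If $a$ is a blowup point, the same holds for the part of this set in $B_1(a)$. Multiplying by $p_c\lambda^{p_c-1}$ and integrating in $\lambda$ gives (iii).
\end{proof}

For Theorem~\ref{second} we need one more lemma. It shows that smallness in $\dot B^{-2\beta}_{\infty,\infty}$ does give local regularity for a short time, in contrast with \cite{BC}, once the weighted energy is bounded.

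\begin{lemma}\label{forward}
There is $\eps_1\in(0,\frac1{16})$ with the following property. Let $v\in\cE(\Lambda,2)$, $y\in\R^n$ and $0<r\le1$. If $|\Phi_{v(-1)}|\le\eps_1$ on $B_r(y)\times(0,r]$, then
\[
|v(x,t)|\le\bigl(4(t+1)\bigr)^{-\beta}\qquad\text{for }x\in B_{r/2}(y),\quad0<t+1\le\eps_1r^2 .
\]
\end{lemma}

\begin{proof}
We prove the bound in the larger region
\[
|x-y|\le r-r^{1/2}(t+1)^{1/4},\qquad0<t+1\le\eps_1r^2 .
\]
Suppose that it fails for $\eps_1=1/k$ and some $v_k,y_k,r_k$. Let $-1+\sigma_k$ be the first time at which equality holds in this region, at a point $x_k$. Then $0<\sigma_k\le r_k^2/k$.

Along a subsequence, $\tilde v_k=(v_k)_{(x_k,-1+2\sigma_k),\sqrt{\sigma_k}}$ generates a flow, with first component $V$. As $\sigma_k/r_k^2\to0$, the rescaled regions contain any given compact subset of $\R^n\times[-2,-1)$ for large $k$. Hence $V$ is a classical solution for $-2<t<-1$, with
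\[
|V|^{b-1}\le\frac1{4(t+2)} .
\]
By Lemma~\ref{regsing}, the points with $t=-1$ are regular, so $|V(0,-1)|=4^{-\beta}$. Moreover $\Phi_{\tilde v_k(-2)}\to0$ pointwise, so $V(-2)=0$.

Let $h(t)=\sup_x\|V(t)\|_{L^2(B_1(x))}$. The bound on the time derivative in \eqref{morrey} shows that
\[
A=\sup_{-2<t<-1}(t+2)^{-1/2}h(t)<\infty .
\]
Apply Duhamel's formula from an initial time tending to $-2$. This gives
\[
h(t)\le\int_{-2}^t\frac{h(t')}{4(t'+2)}\,dt'\le\frac A2\,(t+2)^{1/2}.
\]
Thus $A=0$, which contradicts $V(0,-1)\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{second}]
By Theorem~\ref{main} we may assume that $m<n$. By the Besov embeddings we may assume that $p=q>\max\{1,p_c\}$. Suppose that $\|u(t_k)\|_{\dot B^{s_p}_{p,p}}\le M$ for some positive times $t_k\uparrow T$.

We shall use the following observation. If $\Phi$ is a function with $\ell|\nabla\Phi|\le CM$, then for each $\eta>0$ there is $c(\eta)>0$ such that
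\begin{equation}\label{cell}
|\Phi(x,\ell)|\ge\eta\quad\Longrightarrow\quad\int_{\ell/2}^{2\ell}\int_{B_\ell(x)}|\Phi|^p\,\frac{dx'\,d\ell'}{(\ell')^{n+1}}\ge c(\eta).
\end{equation}

\smallskip
\noindent\textbf{Step 1: the limit flow.} By \eqref{bes2} and \eqref{cell}, $\varphi_\ell*u(t_1)$ tends to $0$ at infinity for each $\ell$. Since $u(t_1)$ has bounded derivatives up to order two, $u(t_1)$ and $\nabla u(t_1)$ tend to $0$ at infinity. By monotonicity and Lemma~\ref{epsreg}, $u$ is bounded up to time $T$ outside a ball. So there is a blowup point, and we may take it to be $0$.

Let $r_k=\sqrt{T-t_k}$. A subsequence of $v_k=u_{(0,T),r_k}$ generates a flow $F$. It is singular at the origin by Lemma~\ref{regsing}(a). It is self-similar by Lemma~\ref{tangent}, because $E_{(0,T)}(\tau)$ has a limit as $\tau\to0$.

By \eqref{bes2}, a subsequence of $\Phi_{u(t_l)}$ converges locally uniformly to a function $\Phi_*$ that obeys the same bounds. By \eqref{cell}, $\Phi_*(r_kx,r_k\ell)\to0$ for each fixed $(x,\ell)$. Choose $l(k)$ so large that $(T-t_{l(k)})/r_k^2\to0$ and
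\[
\Phi_{u(t_{l(k)})}(r_kx,r_k\ell)\to0\qquad\text{for all rational }(x,\ell).
\]
For continuous $g$ we have $\inf_{B_\ell(x)}|g|\le|\varphi_\ell*g(x)|$. Hence $F$ vanishes finally in $\R^n$.

\smallskip
\noindent\textbf{Step 2: $S$ is finite and $W$ tends to $0$ at infinity.} By scale invariance, $g_k=v_k(\cdot,-1)$ has norm at most $CM$. Along a subsequence, the measures $|\Phi_{g_k}|^p\ell^{-n-1}dx\,d\ell$ converge vaguely on $\R^n\times[0,\infty)$ to a finite measure $\omega$. By \eqref{cell}, Lemma~\ref{forward} applies to $v_k$, for large $k$, whenever
\[
\omega\bigl(\overline{B_{2r}(y)}\times[0,2r]\bigr)<c(\eps_1).
\]
In that case $F$ is regular in $B_{r/2}(y)\times(-1,-1+\eps_1r^2)$, and so $y\notin S$. The condition holds for small $r$ unless $\omega(\{(y,0)\})\ge c(\eps_1)$. Hence $S$ is finite.

The condition also holds with $r=1$ for all large $|y|$. By self-similarity and interior estimates, $W$ and $\nabla W$ are therefore bounded outside a ball. Since $g_k\to W$ in $L^2_{loc}$ and $\omega$ is finite, \eqref{cell} shows that $\varphi_\ell*W$ tends to $0$ at infinity for each $\ell$. Thus $W$ tends to $0$ at infinity.

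\smallskip
\noindent\textbf{Step 3: conclusion.} Let $x_0\ne0$. Near $(x_0,0)$ we have $\mu=|U|^{b+1}dx\,dt$, and $(-t)^\beta U\to0$ uniformly as $t\to0$. By Lemma~\ref{regsing}(b), the point $(x_0,0)$ is regular. Lemma~\ref{BU}, with $H=\{0\}$, gives $U=0$.

So $\mu$ is carried by the finitely many curves $t\mapsto(\sqrt{-t}\,y,t)$, $y\in S$. A compact arc of such a curve is covered by $O(r^{-2})$ of the cylinders in \eqref{morrey}. Its measure is therefore $O(r^{n-m})$ for all small $r$, hence zero because $m<n$. Thus $\mu=0$, although the origin is singular.
\end{proof}

\section{Conclusions}

By \cite{BC}, the weakest scale-invariant norms of the initial datum do not predict whether a solution of \eqref{NLH} blows up. We have shown that they do record the blowup when it happens. Outside a finite set of exponents, a singularity forces the solution to have critical size at each intermediate scale. Every scale-invariant Besov norm with $q<\infty$ then grows at least at the rate that it has on self-similar solutions.

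The argument has two limitations. The constants come from compactness, so they are not explicit. And for $b=b_k$ with $k<n$, Theorem~\ref{second} gives no rate. For these exponents Lemma~\ref{ghost} is not available, as solutions may concentrate along submanifolds of codimension $k$; see \cite{dPMW}. A rate would seem to require an estimate of the thickness of this concentration. We leave the following question open. \emph{Let $b=(k+2)/(k-2)$ with $3\le k<n$. Does every solution of \eqref{NLH} that blows up at time $T$ satisfy $\int|u(x,t)|^{p_c}\,dx\ge c|\log(T-t)|$ for $t$ close to $T$?}

\end{document}
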